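\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}

\title[Higher fibering of random Coxeter groups]{Higher Virtual Fibering of Random Right-Angled Coxeter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $k\geq 1$. We prove that, along the random graph process, the associated right-angled Coxeter group virtually fibers with kernel of type $\FP_k(\QQ)$ exactly from the moment when every clique on at most $k$ vertices has two common neighbours until the graph becomes complete. The case $k=1$ is a theorem of Fiz Pontiveros, Glebov and Karpas. After a constant multiple of this hitting time, the commutator subgroup itself fibers with kernel of type $\FP_k$ over $\ZZ$, and of type $\F_k$ if $k\neq 2$. The exception $k=2$ is necessary. The proof also settles a conjecture of Kahle on the integral homology of random flag complexes.
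\end{abstract}

\maketitle

\section{Introduction}

Let $\mathsf P$ be a finiteness property. A group \emph{$\mathsf P$-fibers} if it maps onto $\ZZ$ with kernel of type $\mathsf P$, and it does so \emph{virtually} if some subgroup of finite index does. Recall that a group is of type $\F_k$ if it has a classifying space with finite $k$-skeleton. It is of type $\FP_k$, or $\FP_k(\QQ)$, if the trivial module $\ZZ$, or $\QQ$, has a projective resolution that is finitely generated up to degree $k$. Thus $\F_k\Rightarrow\FP_k\Rightarrow\FP_k(\QQ)$. For $k=1$ all three mean finite generation, and one speaks of \emph{algebraic fibering}.

The \emph{right-angled Coxeter group} of a graph $G=(V,E)$ is
\[W=W(G)=\langle V\mid v^2\ (v\in V),\ [u,v]\ (uv\in E)\rangle .\]
Its commutator subgroup $W'$ has finite index, with $W/W'=\ZZ_2^V$.

Jankiewicz, Norin and Wise~\cite{JNW} used Bestvina--Brady Morse theory~\cite{BB} to show that $W'$ algebraically fibers whenever $G$ carries a so-called legal system. They found such systems in the random graph $\cG(n,p)$ down to $p$ of order $(\log n/n)^{1/2}$. The optimal range is best described by the random graph process $G_0,G_1,\dots,G_{\binom n2}$, which adds the edges one by one in a uniformly random order.

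\begin{theorem}[Fiz Pontiveros--Glebov--Karpas~\cite{FGK}]\label{FGK}
Let $T$ be the first time at which the process has minimum degree $2$. Asymptotically almost surely (a.a.s.), the values of $m$ for which $W(G_m)$ virtually algebraically fibers are those with $T\leq m<\binom n2$.
\end{theorem}

Later work has turned to stronger properties of the kernel. Kielak~\cite{Kielak} for $k=1$, and Fisher~\cite{Fisher} in general, characterised virtual $\FP_k(\QQ)$-fibering by the vanishing of $L^2$-Betti numbers. These numbers are hard to compute for Coxeter groups~\cite{DO}, and their vanishing does not give type $\FP_k$ or $\F_k$. Schesler and Zaremsky~\cite{SZ} extended legal systems to the latter properties and applied them to finite buildings. Italiano, Migliorini and Ng~\cite{IMN} used them to construct hyperbolic groups that $\F_2$-fiber. For random graphs, Davis and Kahle~\cite{DK} studied $H^*(W;\QQ W)$, but we know of no earlier fibering threshold for any $k\geq2$.

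We extend Theorem~\ref{FGK} to every $k$. Say that a graph has property $\cP_k$ if each clique on at most $k$ vertices has at least two common neighbours, and let $T_k$ be the least $m$ for which $G_m$ has $\cP_k$. In particular $T_1=T$.

\begin{theorem}\label{Main}
For every $k\geq1$ there is a constant $C$ such that a.a.s.\ the following hold for all $m$ simultaneously.
\begin{enumerate}[(a)]
\item $W(G_m)$ virtually $\FP_k(\QQ)$-fibers if and only if $T_k\leq m<\binom n2$.
\item If $CT_k\leq m<\binom n2$, then the commutator subgroup of $W(G_m)$ $\FP_k$-fibers, and it $\F_k$-fibers provided that $k\neq2$.
\end{enumerate}
Moreover, if $G\sim\cG(n,p)$ with $p\leq 1-\omega(n^{-2})$ and
\[np^k=\tfrac{k+1}{2}(\log n+\log\log n)+c_n,\]
then the probability that $W(G)$ virtually $\FP_k(\QQ)$-fibers tends to $1$ if $c_n\to\infty$ and to $0$ if $c_n\to-\infty$.
\end{theorem}

By (a), part (b) is optimal up to the value of $C$. We do not know whether one can take $C=1$ for $k\geq2$. The restriction $k\neq2$ cannot be dropped. Indeed, for $p=n^{-\alpha}$ with $1/3<\alpha<1/2$, the group $W'$ a.a.s.\ $\FP_2$-fibers, yet no finite index subgroup of $W$ fibers with finitely presented kernel (Proposition~\ref{notF2}). For $0<\alpha<1/3$, the case $k=3$ supplies a finitely presented kernel.

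Part (b) rests on a new result about the flag complex $L(G)$, whose faces are the cliques of $G$.

\begin{theorem}\label{flag}
For every $k\geq1$ there is a constant $C$ such that, if $np^k\geq C\log n$ and $G\sim\cG(n,p)$, then a.a.s.\ $\widetilde H_i(L(G);\ZZ)=0$ for all $i<k$.
\end{theorem}

Kahle~\cite{Kahle09} proved this conclusion for $p=n^{-\alpha}$ with $\alpha<1/(2k-1)$, and conjectured it for $\alpha<1/k$. He later obtained the sharp threshold over $\QQ$~\cite{Kahle14}, which shows that Theorem~\ref{flag} is optimal up to $C$. DeMarco, Hamm and Kahn~\cite{DHK} did the same for $H_1$ over $\ZZ_2$. For $k\geq3$ our proof shows that $L(G)$ is $(k-1)$-connected. If $1/(k+1)<\alpha<1/k$, then $L(G)$ also collapses to dimension $k$ by a theorem of Malen~\cite{Malen}, so it is a.a.s.\ homotopy equivalent to a wedge of $k$-spheres.

Section~\ref{sec:legal} introduces a more flexible kind of legal system, and Section~\ref{sec:dense} deals with dense graphs. Theorem~\ref{flag} is proved in Section~\ref{sec:flag}. In Section~\ref{sec:construction} we construct legal systems on sparse graphs. Section~\ref{sec:proof} proves Theorem~\ref{Main}, first giving deterministic criteria and then checking them along the process. Section~\ref{sec:F2} treats finite presentability.

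\subsection{Notation}
Throughout, $k$ is fixed, $n$ is large, constants may depend on $k$, and $\log$ is the natural logarithm. We write $N(T)$ for the set of vertices adjacent to all of $T$, with $N(\emptyset)=V$. A \emph{$j$-clique} has $j$ vertices. We put $L=L(G)$ and $L[A]=L(G[A])$. Every complex contains the empty face. A complex is \emph{$j$-acyclic} if its reduced integral homology vanishes in degrees at most $j$, so $(-1)$-acyclic means having a vertex. We call $G$ \emph{$k$-fibered} if $W(G)'$ satisfies the conclusion of Theorem~\ref{Main}(b).

Give the pairs of vertices independent uniform labels in $[0,1]$, and let $G(p)\sim\cG(n,p)$ consist of the pairs with label at most $p$. As $p$ increases, $G(p)$ runs through the random graph process. We use the following principle.
\begin{itemize}
\item[(U)] If $G(p)$ fails a graph property with probability $O(n^{-6})$, uniformly for $p$ in a closed interval $I$, then a.a.s.\ $G(p)$ has the property for all $p\in I$.
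\end{itemize}
To see this, note that a.a.s.\ all labels are more than $n^{-5}$ apart. It then suffices to take a union bound over a grid of mesh at most $n^{-5}$ in $I$.

\section{Legal systems with neutral vertices}\label{sec:legal}

In a legal system of~\cite{JNW}, each vertex has one fixed move and each edge of the Davis complex points up or down. We let the moves depend on the position, and we allow level edges, on which ties are broken by an auxiliary function. Subsets of $V$ are treated as elements of $\ZZ_2^V$, so $+$ is symmetric difference and $|x+y|$ is Hamming distance.

\begin{definition}
A \emph{system} on $G$ consists of a partition of $V$ into \emph{neutral} vertices $V_0$ and \emph{active} vertices $V_1$, a \emph{state} $S(x)\subseteq V_1$ for each $x\in\ZZ_2^V$, and an injection $\theta\colon\ZZ_2^V\to[0,1)$. For all $x$ and all $u\in V$, the \emph{move} $S(x)+S(x+u)$ must be disjoint from $N(u)$, and it must contain $u$ if $u$ is active.

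Put $S^+(x)=S(x)$ and $S^-(x)=V_1\setminus S(x)$. Let $L^\pm(x)$ be the complex of those $\sigma\in L$ for which $\sigma\cap V_1\subseteq S^\pm(x)$ and
\[\theta(x+\rho)<\theta(x)\quad\text{for all non-empty }\rho\subseteq\sigma\cap V_0 .\]
The system is \emph{legal of order $k$} if all the complexes $L^\pm(x)$ are $(k-1)$-acyclic and, when $k\geq3$, simply connected.
\end{definition}

The next proof adapts the Morse-theoretic argument of~\cite{JNW,SZ}.

\begin{proposition}\label{morse}
A graph with a legal system of order $k$ is $k$-fibered.
\end{proposition}

\begin{proof}
The Davis complex $\Sigma$ has vertex set $W$ and a cube $g\langle\sigma\rangle$ for each $g\in W$ and $\sigma\in L$. It is contractible, and $W'$ acts on it freely and cocompactly~\cite{Davis}. Let $\bar g$ be the image of $g$ in $\ZZ_2^V$.

Give the oriented edge $(g,gv)$ the value $\pm1$ if $v\in S^\pm(\bar g)$, and the value $0$ if $v$ is neutral. By the conditions on moves, reversing an edge negates its value, and parallel sides of a square have equal values. So the values are the increments of a function $h\colon W\to\ZZ$ with $h(1)=0$. They are $W'$-invariant, so $\phi=h|_{W'}$ is a homomorphism and $h(ag)=\phi(a)+h(g)$ for $a\in W'$.

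Let $h^\pm(g)=\pm h(g)-\theta(\bar g)$. This function has closed discrete image and is injective on the vertices of each cube. Its minimum on $g\langle\sigma\rangle$ is attained at $g$ precisely when $\sigma\in L^\pm(\bar g)$. In particular every vertex has a higher neighbour, so $h$ is unbounded and $\phi\neq0$.

Let $\Sigma^\pm_t$ be the union of the cubes all of whose vertices have $h^\pm\geq t$. As $t$ decreases, this complex changes by coning off copies of the complexes $L^\pm(x)$. Hence its inclusion in $\Sigma$ is an isomorphism on reduced homology in degrees below $k$, and on $\pi_1$ if $k\geq3$. So every $\Sigma_t^\pm$ is $(k-1)$-acyclic, and $(k-1)$-connected if $k\neq2$. By the criteria of Bieri and Renz~\cite{BR,Renz}, $\ker\phi$ is of type $\FP_k$ when the superlevel complexes for both $\phi$ and $-\phi$ are $(k-1)$-acyclic, and of type $\F_k$ when they are $(k-1)$-connected.
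\end{proof}

We shall verify legality with the following notion.

\begin{definition}
Let $j\geq0$. A set $A\subseteq V$ is a \emph{$j$-core} of $G$ if $L[A\cap N(T)]$ is $(j-1-|T|)$-acyclic for every $T\subseteq V$ with $|T|\leq j$. A subcomplex $\Delta\subseteq L$ is \emph{$A$-saturated} if it contains every $\sigma\in L$ with $\sigma\setminus A\in\Delta$.
\end{definition}

\begin{lemma}\label{saturated}
If $A$ is a $j$-core and $\Delta$ is $A$-saturated, then $\Delta$ is $(j-1)$-acyclic. If $j\geq3$, it is also simply connected.
\end{lemma}

\begin{proof}
Filter the augmented chain complex of $\Delta$ by the number of vertices outside $A$. The $i$th quotient is a direct sum over the $i$-cliques $\tau\in\Delta$ disjoint from $A$. The summand for $\tau$ is the augmented chain complex of $L[A\cap N(\tau)]$, shifted up by $i$. It has no homology in degrees below $j$, by hypothesis if $i\leq j$ and trivially if $i>j$. This proves the first claim.

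Now let $j\geq3$, fix $o\in A$, and take a closed edge path $v_1\dots v_\ell$ in $\Delta$, indexed cyclically. Choose $w_i\in A\cap N(\{o,v_i,v_{i+1}\})$, and join $w_{i-1}$ to $w_i$ by a path in $A\cap N(\{o,v_i\})$. By saturation, $\Delta$ contains the triangle $v_iv_{i+1}w_i$ and the cones over this path with apices $v_i$ and $o$. Together these fill the loop.
\end{proof}

\section{Dense regime}\label{sec:dense}

Put $p^*=n^{-1/(20k)}$. Above $p^*$ no neutral vertices are needed, and we take the moves from a matching of non-edges, as in~\cite[Section 3]{FGK}.

\begin{theorem}\label{dense}
A.a.s.\ every non-complete $G(p)$ with $p\geq p^*$ is $k$-fibered.
\end{theorem}

\begin{proof}
Let $q=1-n^{-5/3}$ and let $F$ be the set of non-edges of $G(q)$. A.a.s.\ $|F|\geq n^{1/3}/3$. Also, $F$ is a.a.s.\ a matching, since the expected number of intersecting pairs in $F$ is $O(n^{-1/3})$. If $p\geq q$ and $G(p)$ is not complete, then $W$ is a direct product of copies of $\ZZ_2$ and at least one infinite dihedral group. So $W'$ is free abelian of positive rank, and we are done.

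Condition on $F$, and let $T$ be a set of $2k$ vertices. The pairs of $F$ disjoint from $T$ lie inside $N(T)$ in $G(p^*)$ independently, each with probability at least $(p^*)^{4k}=n^{-1/5}$. By a union bound, a.a.s.\ every such $N(T)$ contains a pair of $F$.

For $p^*\leq p\leq q$, let $M_v$ be the pair of $F$ containing $v$, or $\{v\}$ if there is none. Let $S_0$ consist of one vertex from each pair. Take $V_0=\emptyset$, $S(x)=S_0+\sum_{v\in x}M_v$, and any $\theta$. Each $S^\pm(x)$ meets every pair of $F$, so any $2k$ vertices have a common neighbour in $S^\pm(x)$. A flag complex in which any $2k$ vertices have a common neighbour is $(k-1)$-connected (Meshulam; see~\cite[Theorem 3.1]{Kahle09}). Hence the system is legal of order $k$, and Proposition~\ref{morse} applies.
\end{proof}

\section{Random flag complexes}\label{sec:flag}

We prove the following strengthening of Theorem~\ref{flag}.

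\begin{theorem}\label{cores}
For all $j\geq0$ and $b>0$ there is a constant $C$ with the following property for large $n$. If $G\sim\cG(\nu,p)$ with $\nu\leq n$, and $A$ is a fixed set of vertices with $|A|p^j\geq C\log n$, then $A$ is a $j$-core with probability at least $1-n^{-b}$.
\end{theorem}

We expose vertices one at a time and show that each destroys, on average, a proportion $\Omega(p^j)$ of the surviving homology. The plan of reducing dimensions over each field, and then controlling the relevant primes by a torsion bound, was used by Hoffman, Kahle and Paquette~\cite{HKP} for Linial--Meshulam complexes. The next lemma makes it work for flag complexes. For fixed $j\geq1$, let $\cZ(B)$ be the group of reduced integral $(j-1)$-cycles of $L[B]$.

\begin{lemma}\label{generate}
If $R$ is a $(j-1)$-core of $G$, then $\cZ(V)$ is generated by the subgroups $\cZ(R\cup\tau)$ with $|\tau|\leq j$.
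\end{lemma}

\begin{proof}
Write a non-zero cycle as a sum of joins $z=\sum_\tau\tau*z_\tau$, where $\tau$ ranges over the cliques of size at most $j$ disjoint from $R$, and $z_\tau$ is a chain in $L[R\cap N(\tau)]$. Take a largest $\tau$ with $z_\tau\neq0$. If $\tau=\emptyset$, then $z\in\cZ(R)$.

Otherwise, maximality and $\partial z=0$ give $\partial z_\tau=0$. So $\partial(\tau*z_\tau)$ is a $(j-2)$-cycle in the $R$-saturated complex $\{\sigma\in L:\sigma\setminus R\subsetneq\tau\}$. By Lemma~\ref{saturated} it equals $\partial y$ for a chain $y$ of that complex. Subtracting $\tau*z_\tau-y\in\cZ(R\cup\tau)$ from $z$ removes the term indexed by $\tau$, and otherwise changes only terms indexed by proper subsets of $\tau$. The lemma follows by repeating this step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cores}]
Call an event \emph{overwhelming} if, for any $b$, its failure probability is at most $n^{-b}$ once $C$ is large enough. We induct on $j$, the case $j=0$ being trivial.

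Let $1\leq|T|\leq j$ and expose the pairs meeting $T$. By Chernoff's inequality, $|A\cap N(T)|\geq|A|p^{|T|}/2$ is overwhelming. The graph on $A\cap N(T)$ is still unexposed, so by induction it is overwhelming that its flag complex is $(j-1-|T|)$-acyclic. There are only $O(n^j)$ sets $T$. Induction also shows that $L[A]$ is $(j-2)$-acyclic. It remains to treat $\widetilde H_{j-1}(L[A])$, for which we may assume $A=V$.

Split $V$ into $j+2$ nearly equal parts. By induction it is overwhelming that the first part is a $(j-1)$-core. Lemma~\ref{generate} then shows that $\cZ(V)$ is generated by cycles that each avoid some part. So it suffices to fix a part $P=\{v_1,\dots,v_\ell\}$, put $U=V\setminus P$, and show that all of $\cZ(U)$ bounds in $L$. Let
\[Q_t=\cZ(U)\Big/\sum_{i\leq t}\cZ(U\cap N(v_i)).\]
A cycle in $N(v_i)$ bounds a cone, so it is enough to prove that $Q_\ell=0$ is overwhelming.

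Let $R$ contain each vertex of $U$ independently with probability $p/2$. Then $|R|p^{j-1}\geq|A|p^j/8$ is overwhelming, and by induction so is the event that $R$ is a $(j-1)$-core of $G[U]$. By Markov's inequality, it is overwhelming that this event has conditional probability at least $1/2$ given $G[U]$. Fix such a $G[U]$, and expose the sets $U\cap N(v_i)$ in order. We claim that for every field $\FF$,
\begin{equation}\label{decay}
\EE\big[\dim(Q_{t+1}\otimes\FF)\mid\text{first $t$ steps}\big]\leq(1-2^{-j-1}p^j)\dim(Q_t\otimes\FF).
\end{equation}
Since $1-(1-p/2)^2\leq p$, we can couple so that $N(v_{t+1})\supseteq R\cup R'$, where $R$ and $R'$ are fresh independent samples as above. Reveal $R$, and suppose that it is a $(j-1)$-core of $G[U]$. By Lemma~\ref{generate}, $Q_t\otimes\FF$ has a basis represented by cycles $z_a\in\cZ(R\cup\tau_a)$ with $|\tau_a|\leq j$. Now reveal $R'$. Each $\tau_a$ lies in $R'$ with probability at least $(p/2)^j$, and in that case $z_a$ dies in $Q_{t+1}$. The dimension falls by at least the number of basis elements that die, which proves~\eqref{decay}.

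The dimensions are at most $n^j$. Hence, for any field and any history, the next $\lfloor\ell/2\rfloor$ steps bring the dimension to zero except with probability
\begin{equation}\label{kill}
n^j\exp\big(-2^{-j-1}p^j\lfloor\ell/2\rfloor\big)\leq n^{j-\Omega(C)}.
\end{equation}
Taking $\FF=\QQ$, it is overwhelming that $Q=Q_{\lfloor\ell/2\rfloor}$ is finite.

To bound $|Q|$, regard $\cZ(U)$ as a lattice in $\ZZ^f$, where $f\leq n^j$ is the number of $j$-cliques in $U$. Each column of the boundary matrix has $j$ non-zero entries, all $\pm1$. By Cramer's rule, each $\cZ(U\cap N(v_i))\otimes\QQ$ is therefore spanned by integer vectors with entries of absolute value at most $j^f$. Choose a basis of $\cZ(U)\otimes\QQ$ among these vectors, using only $i\leq\ell/2$. Since $\cZ(U)$ has covolume at least $1$ in its span, Hadamard's inequality gives $|Q|\leq(\sqrt f\,j^f)^f$. So at most $n^{3j}$ primes divide $|Q|$.

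Finally, apply~\eqref{kill} to the remaining steps with $\FF=\FF_q$, for each of these primes $q$. It is overwhelming that $Q_\ell\otimes\FF_q=0$ for all of them, and then $Q_\ell=0$.
\end{proof}

\section{Construction}\label{sec:construction}

Set $r=100k$ and $s=15r4^r\log n$.

\begin{theorem}\label{construct}
Let $n$ be large, and let $G$ be an $n$-vertex graph with a partition $V=V_0\cup V_1$ such that:
\begin{enumerate}[(i)]
\item every non-empty set of at most $\log^2n$ vertices induces a graph of average degree less than $r$;
\item for $i=0,1$ and every $Z\subseteq V_i$ with $|Z|\leq s$, a uniformly random subset of $V_i\setminus Z$ contains a $k$-core of $G$ with probability at least $1-n^{-33r}$.
\end{enumerate}
Then $G$ has a legal system of order $k$.
\end{theorem}

Note that by (i) all cliques have at most $r$ vertices. We choose the states at random. For $v\in V_1$, put $\pi_v(x)=x\cap(V_0\setminus N(v))$, and let $f_v\colon\ZZ_2^{V_0\setminus N(v)}\to\ZZ_2$ be independent uniformly random functions. Define
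\[S(x)=\{v\in V_1: x_v=f_v(\pi_v(x))\}.\]
Adding a neighbour of $v$ to $x$ changes neither $x_v$ nor $\pi_v(x)$, while adding $v$ changes only $x_v$. So the conditions on moves hold.

Call $x$ \emph{good} if both $S^+(x)$ and $S^-(x)$ contain a $k$-core, and \emph{bad} otherwise. Join two bad points $x,y$ if $x+y\subseteq V_0$ and $|x+y|\leq2r$, and call the components \emph{clusters}. We first show that the clusters are small. We then choose $\theta$ so that, at each bad point, the neutral vertices supply the missing core.

The states at different points are dependent. The next lemma handles this by a weighted form of the halving argument for witness sets (cf.~\cite{KLRS}). Call $U\subseteq\ZZ_2^V$ \emph{separated} if $x+y\subseteq V_0$ and $|x+y|\geq7r$ for all distinct $x,y\in U$.

\begin{lemma}\label{fresh}
Every separated set $U$ with $1\leq|U|\leq n$ contains a point $x$ such that $\pi_v(x)\notin\pi_v(U\setminus\{x\})$ for all but at most $s$ vertices $v\in V_1$.
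\end{lemma}

\begin{proof}
Let $\gamma=2^{-1/(2r)}$. For $x\in U$ and $Z\subseteq V_0$ put
\[\psi(x,Z)=\sum_{z\in U}\gamma^{|(x+z)\cap Z|}\in[1,n].\]
Start with any $x$ and with $Z=\emptyset$. Suppose that some $y\in U\setminus\{x\}$ has $|(x+y)\cap Z|<r$. Choose $T\subseteq(x+y)\setminus Z$ of size $6r$. A point that differs from $x$ in $a$ coordinates of $T$ differs from $y$ in the other $6r-a$, and $\gamma^a+\gamma^{6r-a}\leq9/8$ by convexity. Therefore
\[\psi(x,Z\cup T)+\psi(y,Z\cup T)\leq\tfrac98\gamma^{-r}\psi(x,Z)<1.6\,\psi(x,Z).\]
Replace $(x,Z)$ by whichever of the two new pairs has smaller $\psi$. This multiplies $\psi$ by at most $0.8$, so the procedure stops within $5\log n$ steps. At the end $|Z|\leq30r\log n\leq s$, and $|(x+y)\cap Z|\geq r$ for all $y\in U\setminus\{x\}$.

If $\pi_v(x)=\pi_v(y)$ for such a $y$, then $x+y\subseteq N(v)$, so $v$ has at least $r$ neighbours in $Z$. There are at most $|Z|$ such vertices $v\in V_1$, since otherwise $|Z|$ of them together with $Z$ would violate (i).
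\end{proof}

\begin{lemma}\label{clusters}
With positive probability, every cluster has at most $n^{7r+1}$ points.
\end{lemma}

\begin{proof}
Fix a separated set of $n$ points. By repeated use of Lemma~\ref{fresh}, we can order it as $x^1,\dots,x^n$ so that $\pi_v(x^i)$ differs from all earlier $\pi_v(x^l)$ whenever $v$ lies outside a set $Z_i$ of size at most $s$. Given the earlier states, each of $S^\pm(x^i)\setminus Z_i$ is then a uniformly random subset of $V_1\setminus Z_i$. By (ii), all $n$ points are bad with probability at most $(2n^{-33r})^n$.

Suppose that a cluster has more than $n^{7r+1}$ points, and take a maximal separated subset of it. A Hamming ball of radius $t\geq2$ has at most $n^t$ points, so this subset has at least $n$ points. It is connected by steps of length at most $16r$, and hence contains a set of exactly $n$ points connected by such steps. Walking around a spanning tree shows that $\ZZ_2^V$ contains at most $2^n(n^{16r})^{2n}$ sets of this kind. The probability of a large cluster is thus at most $(4n^{-r})^n<1$.
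\end{proof}

\begin{proof}[Proof of Theorem~\ref{construct}]
Fix states as in Lemma~\ref{clusters}. For a cluster $U$, let $\widehat U=\{x+\rho: x\in U,\ \rho\subseteq V_0,\ |\rho|\leq r\}$. These sets are pairwise disjoint. For $y\in\widehat U$ and $u\in V_0$ put
\[\Phi(y)=\sum_{z\in U}2^{-|y+z|},\qquad\Phi_u(y)=\sum_{z\in U,\ z_u\neq y_u}2^{-|y+z|},\]
and let $\Phi=0$ outside the sets $\widehat U$. Choose an injection $\theta$ such that $\Phi(y)<\Phi(y')$ implies $\theta(y)<\theta(y')$. By Lemma~\ref{saturated}, it suffices to show that each $L^\pm(x)$ is $A$-saturated for some $k$-core $A$. If $x$ is good, any $k$-core inside $S^\pm(x)$ works.

Let $x$ belong to a cluster $U$, so that $\Phi(x)\geq1$, and put $\ell=(7r+2)\log_2n$. Then
\[\sum_{u\in V_0}\Phi_u(x)=\sum_{z\in U}|x+z|\,2^{-|x+z|}\leq\ell\,\Phi(x)+|U|\,n2^{-\ell}\leq(\ell+1)\Phi(x).\]
So the set $Z=\{u\in V_0:\Phi_u(x)\geq4^{-r}\Phi(x)\}$ has size at most $4^r(\ell+1)\leq s$. By (ii) there is a $k$-core $A\subseteq V_0\setminus Z$.

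Let $y=x+\rho$ with $\rho\subseteq V_0$ and $|\rho|<r$, and let $u\in A\setminus\rho$. Since $y_u=x_u$, we have
\[\Phi_u(y)\leq2^{r-1}\Phi_u(x)<2^{-r-1}\Phi(x)\leq\Phi(y)/4 .\]
It follows that $\Phi(y+u)=\frac12\Phi(y)+\frac32\Phi_u(y)<\Phi(y)$, and so $\theta(y+u)<\theta(y)$.

Now suppose that $\sigma\in L$ and $\sigma\setminus A\in L^\pm(x)$, and let $\rho\subseteq\sigma\cap V_0$ be non-empty. Adding the vertices of $\rho\cap A$ one at a time gives
\[\theta(x+\rho)\leq\theta(x+(\rho\setminus A))\leq\theta(x),\]
and at least one inequality is strict. Thus $\sigma\in L^\pm(x)$, as required.
\end{proof}

\begin{corollary}\label{integral}
There is a constant $C_0$ such that a.a.s.\ every non-complete $G(p)$ with $np^k\geq C_0\log n$ is $k$-fibered.
\end{corollary}

\begin{proof}
By Theorems~\ref{dense} and~\ref{construct} and Proposition~\ref{morse}, we need only verify (i) and (ii) for $p\leq p^*$. The probability that $G(p^*)$ violates (i) is at most $\sum_{1\leq t\leq\log^2n}n^t(t^2p^*)^{rt/2}=o(1)$. So a.a.s.\ (i) holds for all $p\leq p^*$.

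For (ii), fix a balanced partition $V_0\cup V_1$, and split each $V_i$ into $2\lceil s\rceil$ nearly equal blocks. Any $Z\subseteq V_i$ of size at most $s$ misses some union $A$ of $\lceil s\rceil$ blocks of $V_i$. There are $n^{O(1)}$ such unions, each of size at least $n/5$. Let $B$ be a uniformly random subset of $A$. Given $b$, Chernoff's inequality and Theorem~\ref{cores} show that, for large $C_0$, the set $B$ fails to be a $k$-core with probability at most $n^{-b}$. By Markov's inequality, the conditional failure probability given $G(p)$ exceeds $n^{-33r}$ with probability at most $n^{33r-b}$. Take $b$ large, sum over $A$, and apply (U).
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Near the hitting time we use $L^2$-Betti numbers. Right-angled Coxeter groups are virtually RFRS (residually finite rationally solvable)~\cite{Agol} and of type $\F_k$ for every $k$. For them, Fisher's theorem therefore reads as follows.

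\begin{theorem}[Fisher~\cite{Fisher}]\label{fisher}
The group $W$ virtually $\FP_k(\QQ)$-fibers if and only if $b_j^{(2)}(W)=0$ for $0\leq j\leq k$.
\end{theorem}

We recall how these numbers are computed; see~\cite{DO,Luck}. For $v\in V$, let $P_v$ be the orthogonal projection of the real Hilbert space $\ell^2(W)$ given by $(P_v\xi)(g)=\frac12(\xi(g)-\xi(gv))$. Projections of adjacent vertices commute. For a subcomplex $K\subseteq L$, let $C^j(K)$ consist of the alternating families $(f_\sigma)$ in $\ell^2(W)$, indexed by the ordered $j$-cliques of $K$, with $P_vf_\sigma=f_\sigma$ for all $v\in\sigma$. In $\|f\|^2=\sum_\sigma\|f_\sigma\|^2$, each clique is counted once. Put
\[(\delta f)_{v_0\dots v_j}=\sum_i(-1)^iP_{v_i}f_{v_0\dots\widehat{v_i}\dots v_j}.\]
Let $Z^j(K)$ be the kernel of $\delta$ on $C^j(K)$, and let $B^j(K)$ be the closure of $\delta C^{j-1}(K)$. Set $\beta_j(K)=\dim Z^j(K)-\dim B^j(K)$, where $\dim$ now denotes von Neumann dimension over $W$. Up to a scalar factor in $\delta$, the complex $C^*(L)$ is the complex of square-summable cubical cochains on $\Sigma$. Hence $\beta_j(L)=b_j^{(2)}(W)$.

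Von Neumann dimension vanishes only on the zero module, and it satisfies the rank-nullity formula when images are replaced by their closures. Each $j$-clique contributes $2^{-j}$ to $\dim C^j(K)$. So if $G$ has $c_i$ cliques of size $i$, then
\begin{equation}\label{count}
2^{j}\beta_j(L)\geq c_j-2c_{j-1}-\tfrac12c_{j+1}.
\end{equation}
Note also that restriction maps $Z^j(L)$ into $Z^j(K)$, and maps $B^j(L)$ onto a dense subspace of $B^j(K)$.

\subsection{Pseudorandom graphs}

For $j\geq1$, let $\lambda_j(G)$ be the least $\lambda\geq0$ with the following property: for every $(j-1)$-clique $\tau$, the adjacency matrix $M$ of $G[N(\tau)]$ satisfies $\langle M\xi,\xi\rangle\leq\lambda\|\xi\|^2$ for all vectors $\xi$ with coordinate sum zero. Put
\[d_j(G)=36j(\lambda_j(G)+1)+2r+1.\]
The next lemma is a version of Garland's method~\cite{Garland}, which Kahle~\cite{Kahle14} applied to the rational cohomology of random flag complexes. The additional input here is the spectral radius of a tree.

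\begin{lemma}\label{garland}
Let $G$ satisfy (i), and let $K\subseteq L$ be a subcomplex. Suppose that each $j$-clique $\sigma\in K$ has $|N(\sigma)|>d_j(G)$ and lies in at most one $(j+1)$-clique of $G$ that is not in $K$. Then $\beta_j(K)=0$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_j(G)+1$. Let $f\in Z^j(K)$ be orthogonal to $B^j(K)$; we must show that $f=0$. Orthogonality says that $\sum_{u:u\tau\in K}f_{u\tau}=0$ for each $(j-1)$-clique $\tau\in K$. If $uv\tau\in K$, then $P_u$ and $P_v$ commute, so $\langle P_vf_{u\tau},P_uf_{v\tau}\rangle=\langle f_{u\tau},f_{v\tau}\rangle$. Expanding $\|\delta f\|^2=0$ therefore gives
\begin{equation}\label{bochner}
\sum_{\sigma}\ \sum_{u:u\sigma\in K}\langle P_uf_\sigma,f_\sigma\rangle=\sum_\tau\ \sum_{(u,v):uv\tau\in K}\langle f_{u\tau},f_{v\tau}\rangle,
\end{equation}
where $\sigma$ and $\tau$ range over the cliques of $K$ of sizes $j$ and $j-1$.

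By hypothesis, the $1$-skeleton of the link of $\tau$ in $K$ is an induced subgraph of $G[N(\tau)]$ with a matching removed. Apply the definition of $\lambda_j(G)$ to the vectors $(f_{u\tau}(g))_u$, extended by zero, and sum over $g\in W$. This bounds the right side of~\eqref{bochner} by $\lambda\sum_{\tau,u}\|f_{u\tau}\|^2=j\lambda\|f\|^2$.

By (i), any $2r+1$ vertices induce an $r$-colourable graph, and so contain an independent triple. The link of $\sigma$ in $K$ has more than $36j\lambda+2r$ vertices. It therefore contains more than $12j\lambda$ disjoint triples that are independent in $G$. Such a triple $u,v,w$ generates $\ZZ_2*\ZZ_2*\ZZ_2$. The Cayley graph of this group is the $3$-regular tree, whose adjacency operator has norm $2\sqrt2$~\cite{Kesten}. Hence $P_u+P_v+P_w\geq(3-2\sqrt2)/2>1/12$. If $f\neq0$, the left side of~\eqref{bochner} thus exceeds $j\lambda\|f\|^2$, a contradiction.
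\end{proof}

At the hitting time a few cliques have too few common neighbours for this lemma. Like the vertices of low degree in~\cite{FGK}, they can be treated separately because they are far apart.

\begin{theorem}\label{pseudo}
Let $G$ satisfy (i), and let $\cB$ be a family of $k$-cliques such that:
\begin{enumerate}[(1)]
\item every $k$-clique outside $\cB$ has more than $d_k(G)$ common neighbours;
\item every member of $\cB$ has two non-adjacent common neighbours;
\item if $\rho,\rho'$ are $(k+1)$-cliques, possibly equal, with $|\rho\cap\rho'|\geq k$, then $\rho\cup\rho'$ contains at most one member of $\cB$.
\end{enumerate}
Then $\beta_k(L)=0$.
\end{theorem}

\begin{proof}
Let $K$ consist of the cliques containing no member of $\cB$. If a $k$-clique of $K$ lay in two $(k+1)$-cliques outside $K$, these would contain distinct members of $\cB$, contrary to (3). So $\beta_k(K)=0$ by Lemma~\ref{garland}.

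Suppose that $f\in Z^k(L)$ restricts to zero on $K$. Let $\sigma\in\cB$, and take non-adjacent $u,v\in N(\sigma)$. By (3), $\sigma$ is the only member of $\cB$ in $u\sigma$ or $v\sigma$, so $\delta f=0$ gives $P_uf_\sigma=P_vf_\sigma=0$. Thus $f_\sigma$ is constant on cosets of the infinite group $\langle u,v\rangle$. Being square-summable, it is zero. Restriction is therefore injective on $Z^k(L)$, and
\[\dim Z^k(L)\leq\dim Z^k(K)=\dim B^k(K)\leq\dim B^k(L).\qedhere\]
\end{proof}

The obstruction before the hitting time is the following.

\begin{proposition}\label{obstruction}
Let $j\geq1$, let $\sigma$ be a $j$-clique with $|N(\sigma)|\leq1$, and let $K$ consist of the cliques not containing $\sigma$. If $\beta_{j-1}(K)=0$, then $\beta_j(L)>0$.
\end{proposition}

\begin{proof}
The complexes $K$ and $L$ have the same cochains in degrees below $j$, and
\[Z^{j-1}(L)\subseteq Z^{j-1}(K)=B^{j-1}(K)=B^{j-1}(L)\subseteq Z^{j-1}(L).\]
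Hence $\dim B^j(L)=\dim B^j(K)$, and so restriction to $K$ is injective on $B^j(L)$.

Let $f_\sigma$ be the character of the finite group $\langle\sigma\cup N(\sigma)\rangle$ that is $-1$ on $\sigma$ and $1$ on $N(\sigma)$, extended by zero to $W$. Let $f$ vanish on all other $j$-cliques. Then $f$ is a non-zero element of $Z^j(L)$ that restricts to zero on $K$, so $f\notin B^j(L)$.
\end{proof}

\subsection{Assembling the proof}

Let $C_1$ be a large constant. Put $p_0^\pm=0$, and for $1\leq j\leq k$ define $p_j^\pm$ by
\[n(p_j^-)^j=\tfrac{j+1}2\log n+\tfrac j2\log\log n,\qquad n(p_j^+)^j=C_1\log n.\]
Let $t_j$ be the least $p$ for which $G(p)$ has $\cP_j$. Since $p_k^+\leq p^*$, we may assume that (i) holds for all $p\leq p_k^+$. The property $\cP_j$ is not monotone when $j\geq2$, so we need the following lemma.

\begin{lemma}\label{times}
For $1\leq j\leq k$, a.a.s.\ $p_j^-<t_j\leq p_j^+$ and $G(p)$ has $\cP_j$ for all $p\geq t_j$. Moreover, $nt_j^j-\frac{j+1}2(\log n+\log\log n)$ is bounded in probability.
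\end{lemma}

\begin{proof}
By Chernoff's inequality, a.a.s.\ every set of at most $j$ vertices has two common neighbours in $G(p_j^+)$. So $\cP_j$ holds from $p_j^+$ onwards, and from $p_{j-1}^+$ onwards only $j$-cliques can violate it.

Let $p'\leq p\leq p_j^+$, and put $D=np^j$ and $\eta=(1+D)e^{-D}$. Let $Y$ count the $j$-cliques of $G(p')$, and let $X$ count those having at most one common neighbour in $G(p)$. Then $\EE X\sim\eta\,\EE Y$. If $X>0$, then $\cP_j$ fails throughout $[p',p]$.

Take two distinct $j$-sets. A vertex outside their union is a common neighbour of both with probability $\gamma\leq p^{j+1}=o(1/n)$. The probability that each set has at most one common neighbour outside the union is therefore at most
\[\big((1+D)^2+n\gamma\big)(1-2p^j+\gamma)^{n-2j-2}=(1+o(1))\eta^2.\]
Hence $\EE X^2\leq\EE X+(1+o(1))\eta^2\,\EE Y^2$. For clique counts it is standard that $\EE Y^2\sim(\EE Y)^2$ when $\EE Y\to\infty$. So a.a.s.\ $X>0$ whenever $\EE X\to\infty$.

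If $D\asymp\log n$ and $p'\geq p/2$, then
\begin{equation}\label{mean}
\EE X\asymp(n\log n)^{(j+1)/2}e^{-D}.
\end{equation}
For $[p',p]=[p_j^-/2,p_j^-]$ this has order $\sqrt{\log n}$. For the intervals $[p_{j-1}^-,n^{-1/j}]$ and $[n^{-1/j},p_j^-/2]$, the mean $\EE X$ is at least a positive power of $n$. By induction on $j$, a.a.s.\ $t_j>p_j^-$.

After $t_j$, the property $\cP_j$ can be lost only if a $j$-clique is created during $[p_j^-,p_j^+]$ and has at most one common neighbour at that moment. This is impossible for $j=1$. For $j\geq2$ we use $dp/p=dD/(jD)$ to bound the expected number of such cliques by
\begin{align*}
O\Big(\int_{p_j^-}^{p_j^+}n^jp^{\binom j2}\eta\,\frac{dp}{p}\Big)
&=O\Big(\frac{(n\log n)^{(j+1)/2}}{\log n}\,e^{-n(p_j^-)^j}\Big)\\
&=O\big((\log n)^{-1/2}\big).
\end{align*}

For the last assertion, let $D=\frac{j+1}2(\log n+\log\log n)+c$ with $|c|\to\infty$ slowly. By~\eqref{mean}, $\EE X\asymp e^{-c}$. If $c\to\infty$, take $p'=p$ to get $t_j\leq p$ a.a.s. If $c\to-\infty$, take $p'=p_j^-$ to get $t_j>p$ a.a.s.
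\end{proof}

\begin{lemma}\label{eigen}
If $np^j\geq\log n$, then $d_j(G(p))=O(\sqrt{np^j})$ with probability $1-O(n^{-6})$, uniformly in $p$.
\end{lemma}

\begin{proof}
We use the following case of~\cite[Theorem 5.2]{LR}. For each $b$ there is $c$ such that, if $d\geq\max(\nu p,\log\nu)$, the adjacency matrix $M$ of $\cG(\nu,p)$ satisfies $\|M-\EE M\|\leq c\sqrt d$ with probability at least $1-\nu^{-b}$.

Fix a $(j-1)$-set $\tau$. By Chernoff's inequality, $\nu=|N(\tau)|$ is within a factor $2$ of $np^{j-1}\geq n^{1/j}$, except with probability $\exp(-\Omega(n^{1/j}))$. Condition on $N(\tau)$ and apply the quoted bound with $d=2np^j$ and $b=j(j+6)$. Since $\EE M$ is negative semidefinite on vectors with coordinate sum zero, a union bound over $\tau$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
We have $t_k>p_k^-$ and $p_k^+=O(p_k^-)$. So for a suitable $C$, a.a.s.\ $G(p_k^+)$ has at most $CT_k$ edges, and (b) follows from Corollary~\ref{integral}. The statement about $\cG(n,p)$ follows from (a) and Lemma~\ref{times}.

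It remains to prove (a). The complete graph gives a finite group, and Corollary~\ref{integral} covers all other graphs with $p\geq p_k^+$. By Lemma~\ref{times}, the three cases below cover $[0,p_k^+]$. In each case the conclusion holds a.a.s.\ for all $p$ in the range, and we finish by applying Theorem~\ref{fisher}.

\smallskip\noindent\textbf{\emph{Case 1:}} $p_{j-1}^+\leq p<t_j$ for some $1\leq j\leq k$. We show that $\beta_j(L)>0$. Since $\cP_j$ fails, some $j$-clique $\sigma$ has at most one common neighbour. By Proposition~\ref{obstruction}, it suffices to check that $\beta_{j-1}(K)=0$ for the complex $K$ defined there.

If $j=1$, an element of $Z^0(K)$ is invariant under the infinite group $\langle V\setminus\sigma\rangle$, so it is zero. If $j\geq2$, then Chernoff's inequality and Lemma~\ref{eigen} show that, with probability $1-O(n^{-6})$, every $(j-1)$-set has at least $np^{j-1}/2>d_{j-1}(G(p))$ common neighbours. By (U), a.a.s.\ every such set has more than $d_{j-1}(G(p))$ common neighbours for all $p\in[p_{j-1}^+,p_j^+]$. The only $j$-clique missing from $K$ is $\sigma$, so Lemma~\ref{garland} gives $\beta_{j-1}(K)=0$.

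\smallskip\noindent\textbf{\emph{Case 2:}} $p_j^-\leq p\leq p_j^+$ for some $1\leq j<k$. Let $c_i(p)$ count the $i$-cliques of $G(p)$. We have $\EE c_{i+1}(p)/\EE c_i(p)\asymp np^i$. In this range $np^j\to\infty$ and $np^{j+1}\to0$, while $p_j^+=O(p_j^-)$. By the inequalities of Markov and Chebyshev, a.a.s.\ both $c_j(p_j^+)$ and $c_{j+2}(p_j^+)$ are $o(c_{j+1}(p_j^-))$. Clique counts increase with $p$, so~\eqref{count} gives $\beta_{j+1}(L)>0$ throughout the range.

\smallskip\noindent\textbf{\emph{Case 3:}} $t_k\leq p\leq p_k^+$. Here $\beta_0(L)=0$ because $W$ is infinite. If $k\geq2$, then Corollary~\ref{integral} for $k-1$ and Theorem~\ref{fisher} give $\beta_j(L)=0$ for all $j<k$. We obtain $\beta_k(L)=0$ from Theorem~\ref{pseudo}.

Call a $k$-set \emph{thin} if it has at most $(\log n)^{2/3}$ common neighbours in $G(p_k^-)$, and let $\cB$ be the family of thin cliques of $G(p)$. By Lemma~\ref{eigen} and (U), a.a.s.\ $d_k(G(p))=O(\sqrt{\log n})$ on all of $[p_k^-,p_k^+]$. This gives (1).

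For (2) and (3), fix a set $Y$ of at most $k+2$ vertices, and consider only the edges of $G(p_k^-)$ leaving $Y$. The number of outside vertices adjacent to all of a given $k$-subset of $Y$ is binomial with mean $(\frac{k+1}2+o(1))\log n$. For two distinct $k$-subsets, the number adjacent to all of at least one of them is binomial with mean $(k+1+o(1))\log n$. So, whatever the labels inside $Y$, one given subset is thin with probability at most $n^{-(k+1)/2+o(1)}$, and two are both thin with probability at most $n^{-(k+1)+o(1)}$.

In $G(p_k^+)$, the expected number of pairs $\rho,\rho'$ as in (3) is $n^{(k+1)/2+o(1)}$, and the expected number of $(k+2)$-cliques is $n^{(k+1)/2-1/k+o(1)}$. Hence a.a.s.\ no such $\rho\cup\rho'$ contains two thin sets, and no $(k+2)$-clique contains a thin set. Both facts pass to $G(p)$. The first gives (3). By the second, the common neighbours of a member of $\cB$ are pairwise non-adjacent. There are at least two of them by Lemma~\ref{times}, which gives (2).
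\end{proof}

\section{Finitely presented kernels}\label{sec:F2}

We finish by justifying the exception in Theorem~\ref{Main}(b).

\begin{proposition}\label{notF2}
Let $\varepsilon>0$ and $n^{-1/2+\varepsilon}\leq p\leq n^{-1/3-\varepsilon}$. Then a.a.s.\ $W(G(p))$ does not virtually $\F_2$-fiber.
\end{proposition}

\begin{proof}
By the proof of Corollary~\ref{integral}, a.a.s.\ (i) and (ii) hold with $k=2$. Every clique $\sigma$ then misses a $2$-core, so $L[V\setminus\sigma]$ is $1$-acyclic by Lemma~\ref{saturated}. By~\cite[Section 8.5]{Davis}, $H^i(W;\ZZ W)$ is a direct sum of groups of the form $\widetilde H^{i-1}(L[V\setminus\sigma])$ with $\sigma\in L$. It therefore vanishes for $i\leq2$, and so does $H^i(\Gamma;\ZZ\Gamma)$ for every subgroup $\Gamma$ of finite index.

Suppose that such a $\Gamma$ maps onto $\ZZ$ with finitely presented kernel $\Lambda$. For $i=0,1$, the group $H^i(\Lambda;\ZZ\Gamma)$ is a direct sum of copies of $H^i(\Lambda;\ZZ\Lambda)$, which $\ZZ$ permutes simply transitively. The Hochschild--Serre spectral sequence gives
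\[H^i(\Lambda;\ZZ\Lambda)\cong H^1\big(\ZZ;H^i(\Lambda;\ZZ\Gamma)\big)\hookrightarrow H^{i+1}(\Gamma;\ZZ\Gamma)=0,\]
so $\Lambda$ is one-ended. By Jackson's theorem~\cite{Jackson}, an extension of infinite finitely presented groups, one of which is one-ended, is simply connected at infinity. Thus $\Gamma$, and hence $W$, is simply connected at infinity. This forces $L$ to be simply connected~\cite[Section 9.2]{Davis}. However, Babson~\cite[Theorem 1.1]{Babson} showed that a.a.s.\ $\pi_1(L)\neq1$ in this range of $p$; see also~\cite{CFH}.
\end{proof}

\end{document}
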